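\documentclass{article}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{fullpage}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\eps}{\varepsilon}
\newcommand{\sm}{\setminus}

\begin{document}

\title{\bf Graphs with chromatic number $k$ induce Betti sum $k^{1-o(1)}$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every graph with chromatic number $k$ induces a graph whose independence complex has Euler characteristic at least $k^{1-o(1)}$ in absolute value, and hence Betti numbers of sum at least $k^{1-o(1)}$. Complete graphs show that the exponent is optimal. This determines the exponent in two conjectures of Kalai and Meshulam, whose qualitative form was proved by Scott and Seymour.
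\end{abstract}

\section{Introduction}

The easiest way to force $k$ colors is to contain a clique on $k$ vertices. Graphs of large chromatic number need not contain even a triangle, but one can hope that they always induce something which is, in a suitable sense, as complicated as a large clique.

Kalai and Meshulam proposed in the 1990s to measure this topologically (see \cite{bct,ssx}). The \emph{independence complex} of a graph $H$ has the stable sets of $H$ as its faces. Let $bn(H)$ be the sum of its reduced Betti numbers, and let $f(H)$ be the number of stable sets of even size minus the number of stable sets of odd size. Then $-f(H)$ is the reduced Euler characteristic of the complex, so $|f(H)|\le bn(H)$ over every field. The independence complex of $K_k$ consists of $k$ points, and $|f(K_k)|=bn(K_k)=k-1$. Kalai and Meshulam conjectured that a graph with large chromatic number has an induced subgraph $H$ with large $bn(H)$, and even one with large $|f(H)|$.

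Bonamy, Charbit and Thomass\'e \cite{bct} settled the first case. They showed that large chromatic number forces an induced cycle of length divisible by three, and such a cycle has $|f|=2$. These cycles are the only minimal graphs with $|f|>1$, by a theorem of Chudnovsky, Scott, Seymour and Spirkl \cite{csss}, and the only minimal graphs with $bn>1$, by results of Zhang and Wu \cite{zw} and Kim \cite{kim}. Scott and Seymour \cite{ssx} proved both conjectures in full, by finding either a large clique or many such cycles with no edges between them. Their proof goes by induction on the clique number and comes with no explicit bound. For other relations between coloring and the homology of independence complexes, see Engstr\"om \cite{eng1,eng2}.

These results leave open the comparison from which we started. A graph with chromatic number $k$ induces a complicated graph, but could it be far less complicated than $K_k$? We show that it cannot. Write
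\[
\beta(G)=\max\{|f(H)| : H \text{ is an induced subgraph of } G\}.
\]
Our main result, Theorem~\ref{final}, states that for some absolute constant $C$, every graph $G$ with chromatic number $k\ge4$ satisfies
\[
\beta(G)\ \ge\ \frac{k}{(\log k)^{C\log\log k}} .
\]
Thus complete graphs are extremal in both conjectures, up to a factor $k^{o(1)}$. Equivalently, the largest chromatic number of a graph in which all induced subgraphs have $bn\le b$, or merely $|f|\le b$, is $b^{1+o(1)}$. We do not know whether it is $O(b)$, and we do not settle whether three colors suffice when $b=1$.

On the way we prove a bound involving the clique number (Theorem~\ref{twoparam}):
\[
\log\chi(G)=O\Bigl(\sqrt{\log(2\beta(G))\,\log(\omega(G)+1)}\Bigr).
\]
This trade-off is sharp up to the implied constant. Indeed, for fixed $a$ and large $n$ there are graphs on $n$ vertices with no stable set larger than $a$ and with $\omega\le n^{O(1/a)}$ \cite{spencer}. They have $\chi\ge n/a$ and $\beta\le(n+1)^a$.

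Here is the idea of the proof. Suppose that the ratio $\chi/\beta$ is large. Then many vertices $y$ have, among their non-neighbors, a set whose ratio is smaller only by a logarithmic factor. By the second bound above, there is a polynomially large clique of such vertices $y$. We repeat the argument among the non-neighbors of each $y$, and obtain a tree of large cliques, which we call a cascade. Finally, a deep cascade yields an induced subgraph with very many small maximal stable sets. By Parseval's identity this makes $\beta$ large, a contradiction. We use the theorem of \cite{bct} as the base of an induction. Our other tools are Ramsey's theorem, the minimax theorem, and two standard facts on VC-dimension.

Graphs are finite and simple, and logarithms are in base $2$. The vertex set of $G$ is $V$, and we identify a subset $X$ of $V$ with the graph it induces, writing $\chi(X)$, $f(X)$, $\beta(X)$, and so on. The empty set is allowed, and $f(\emptyset)=1$, so $\beta\ge1$. We denote by $N(X)$ the set of vertices having a neighbor in $X$, and we let $N[X]=X\cup N(X)$. Two sets are \emph{anticomplete} if they are disjoint and no edge joins them. Borrowing a word from \cite{bct}, we use \emph{trinity 0 cycle} for an induced cycle of length divisible by three. Triangles are included.

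\section{Signed counts of stable sets}

We collect here the four properties of $\beta$ that we need.

\begin{fact}\label{cycles}
If $G$ has $t$ pairwise anticomplete trinity 0 cycles, then $\beta(G)\ge2^t$.
\end{fact}

\begin{proof}
We have $f(X\cup Y)=f(X)f(Y)$ when $X$ and $Y$ are anticomplete. Moreover $f(C_n)$ is the trace of the $n$th power of $\left(\begin{smallmatrix}1&-1\\1&0\end{smallmatrix}\right)$, which is $2\cos(n\pi/3)$.
\end{proof}

A clique $T$ has $f(T)=1-|T|$, so $\omega\le\beta+1$. The next lemma lets each vertex of a clique contribute more than one.

\begin{lemma}\label{clique}
Let $T\subseteq U$ be a clique. For $y\in T$, let $P_y$ be the set of vertices of $U\sm T$ whose only non-neighbor in $T$ is $y$. Then $\sum_{y\in T}\beta(P_y)\le2\beta(U)$.
\end{lemma}

\begin{proof}
Choose $S_y\subseteq P_y$ with $|f(S_y)|=\beta(P_y)$, and let $S$ be the union of the sets $S_y$. The non-neighbors of $y$ in $S$ form exactly $S_y$. Hence, for every $T'\subseteq T$,
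\[
f(S\cup T')=f(S)-\sum_{y\in T'}f(S_y).
\]
Let $T^+$ be the set of those $y$ with $f(S_y)>0$, and let $T^-=T\sm T^+$. The sum in the statement equals $f(S\cup T^-)-f(S\cup T^+)$.
\end{proof}

The last two properties come from one expansion. Consider the polynomial
\[
F(x)=\sum_I(-1)^{|I|}\prod_{v\in I}x_v ,
\]
where here and below $I$ ranges over the stable sets of $G$. Its value at the indicator vector of $S$ is $f(S)$. Given numbers $p_v\in(0,1)$, we can write
\[
F(x)=\sum_I a_I\prod_{v\in I}(x_v-p_v),
\]
since subsets of stable sets are stable. If $I$ is a maximal stable set, then $a_I=(-1)^{|I|}$. Now let the $x_v\in\{0,1\}$ be independent random variables with means $p_v$. The products above are orthogonal, and so
\begin{equation}\label{parseval}
\sum_I a_I^2\prod_{v\in I}p_v(1-p_v)=\mathbb E\,F(x)^2\le\beta(G)^2 .
\end{equation}

\begin{lemma}\label{maximal}
Every induced subgraph of $G$ has at most $4^\ell\beta(G)^2$ maximal stable sets of size at most $\ell$.
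\end{lemma}

\begin{proof}
Apply \eqref{parseval} to this subgraph, with all $p_v=1/2$.
\end{proof}

For a probability measure $\nu$ on $V$ and $\lambda>0$, we define
\[
Z(\lambda)=\sum_I\prod_{v\in I}\bigl(e^{\lambda\nu(v)}-1\bigr)=\sum_{j\ge0}\sigma_j\frac{\lambda^j}{j!},
\]
where $\sigma_j$ is the probability that $j$ vertices sampled independently from $\nu$ span no edge. To see the equality, group the sequences of samples according to their underlying set $I$.

\begin{lemma}\label{growth}
We have $Z(\lambda)^2\le\beta(G)^2\,Z(4\lambda)$.
\end{lemma}

\begin{proof}
We may delete the vertices of measure zero. Let $w_v=e^{\lambda\nu(v)}-1$ and $p_v=w_v/(1+2w_v)$. Then $Z(\lambda)=F(-w)$, so the Cauchy--Schwarz inequality and \eqref{parseval} give
\[
Z(\lambda)^2\le\beta(G)^2\sum_I\prod_{v\in I}\frac{(w_v+p_v)^2}{p_v(1-p_v)}
=\beta(G)^2\sum_I\prod_{v\in I}4w_v(1+w_v).
\]
Finally $4w_v(1+w_v)\le(1+w_v)^4-1=e^{4\lambda\nu(v)}-1$.
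\end{proof}

\section{Excluding triangles}

In this section we show that $\beta$ is much larger than $\chi$ in triangle-free graphs of large chromatic number. As in \cite{ssx}, we do so by finding many anticomplete trinity 0 cycles. We start with balls of radius two, for which Scott and Seymour \cite{ssiv} prove more general results.

\begin{fact}\label{ball}
If $G$ has no triangle and no induced $C_6$, then $\chi(N[N[v]])\le3$ for every vertex $v$.
\end{fact}

\begin{proof}
It suffices to show that the vertices at distance two from $v$ induce a bipartite graph. Otherwise they contain an induced cycle with vertices $x_i$, $i\in\mathbb Z_n$, where $n\ge5$. Let $T_i=N(x_i)\cap N(v)$, which is nonempty. Note that a chord of a $6$-cycle of $G$ can only join opposite vertices.

One of $T_{i-1}$ and $T_{i+1}$ contains the other, since $a\in T_{i-1}\sm T_{i+1}$ and $a'\in T_{i+1}\sm T_{i-1}$ would give the induced cycle $v\,a\,x_{i-1}x_ix_{i+1}a'$. We may assume that $|T_0|$ is minimum. Then $T_0\subseteq T_{-2}\cap T_2$. Taking $a\in T_0$ and $a'\in T_{-1}\cap T_1$, we obtain the induced $6$-cycle $a\,x_{-2}x_{-1}a'x_1x_2$, a contradiction.
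\end{proof}

The construction of the sets $A_i$ and $B_i$ in the next proof is taken from Chudnovsky, Scott, Seymour and Spirkl \cite{pure}.

\begin{lemma}\label{cheap}
There is a constant $C\ge1$ with the following property. Let $m\ge1$ be an integer, and let $G$ be a triangle-free graph with $\chi(G)>Cm$ in which no two anticomplete sets both have chromatic number at least $m$. Then $G$ has a trinity 0 cycle $H$ with $\chi(N[H])\le Cm$.
\end{lemma}

\begin{proof}
If $H$ is an induced $C_6$, then $N[H]$ is the union of six stable sets and we are done. So we may assume that Fact~\ref{ball} applies. By Ramsey's theorem, there is $n$ such that every $27$-coloring of the triples of $\{1,\dots,n\}$ has a monochromatic set of seven elements. Let $M=(2n+1)m+6n^2$. We choose $C$, independently of $m$, so that $Cm\ge(n+1)(2m+M+1)$.

We construct sets $A_i,B_i$ for $i=1,\dots,n$ in turn, maintaining
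\[
\chi(N[A_1\cup\dots\cup A_i])\le2im \qquad\text{and}\qquad M\le\chi(N[B_i])\le M+1 .
\]
After deleting $N[A_j\cup B_j]$ for all $j<i$, there remains a component $K$ with $\chi(K)\ge m$. Grow a connected set $A_i\subseteq K$ one vertex at a time, and stop as soon as
\[
X_i=N[A_i]\sm N[A_1\cup\dots\cup A_{i-1}]
\]
has chromatic number at least $m$. This happens at the latest when $A_i=K$. The closed neighborhood of a vertex is bipartite, so $\chi(X_i)\le m+1\le2m$. By hypothesis $\chi(V\sm N[X_i])<m$. Hence
\[
\chi(N[X_i\sm A_i])\ge\chi(G)-m-2nm\ge M .
\]
Let $B_i$ be a minimal subset of $X_i\sm A_i$ with $\chi(N[B_i])\ge M$. This completes the step.

The sets $A_i$ are connected and pairwise anticomplete. Every vertex of $B_i$ has a neighbor in $A_i$, and $B_i$ is anticomplete to $A_j$ for $j\ne i$. Let $A$ be the union of the $A_i$, and let $D_i=N[B_i]\sm N[A]$. Then $\chi(D_i)\ge m+6n^2$.

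Next we choose, for all pairs $i<j$, pairwise anticomplete induced paths $R_{ij}$ with at most four vertices. The path $R_{ij}$ will have ends $h_{ij}\in B_i$ and $h_{ji}\in B_j$, and its internal vertices will be outside $N[A]$. Suppose that some of these paths have been chosen. They have at most $2n^2$ vertices in total, so by Fact~\ref{ball} the vertices within distance two of them induce a $6n^2$-colorable graph. What remains of $D_i$ and of $D_j$ after deleting these vertices has chromatic number at least $m$. So there are remaining vertices $x\in D_i$ and $x'\in D_j$ which are equal or adjacent. Take neighbors $h_{ij}\in B_i$ of $x$ and $h_{ji}\in B_j$ of $x'$, and let $R_{ij}$ be a shortest path between them inside $\{h_{ij},x,x',h_{ji}\}$.

For distinct $i,j,l$, fix an induced path $P^i_{jl}=P^i_{lj}$ between $h_{ij}$ and $h_{il}$ with internal vertices in $A_i$. Color each triple $i<j<l$ by the lengths of $P^i_{jl}$, $P^l_{ij}$ and $R_{ij}$ modulo $3$. After renumbering, $\{1,\dots,7\}$ is monochromatic. Let $H$ be the cycle formed by our paths which visits $A_1,A_4,A_2,A_5,A_3,A_6$ in this order. It is induced. The three paths through $A_1,A_2,A_3$ have equal lengths modulo $3$. So do the three paths through $A_4,A_5,A_6$, and so do the six paths $R_{ij}$. Thus $H$ is a trinity 0 cycle. It has at most $24$ vertices outside $A$, so $\chi(N[H])\le2nm+48\le Cm$.
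\end{proof}

\begin{theorem}\label{trianglefree}
A triangle-free graph without $t$ pairwise anticomplete trinity 0 cycles has chromatic number at most $2^{O(\log^2(2t))}$.
\end{theorem}

\begin{proof}
Let $g(t)$ be the supremum of the chromatic numbers of these graphs. The theorem of \cite{bct} says that $g(1)$ is finite. Let $t\ge2$, let $G$ be such a graph, and let $m=g(\lceil t/2\rceil)+1$. No two anticomplete sets of $G$ both have chromatic number at least $m$. So either $\chi(G)\le Cm$, or Lemma~\ref{cheap} gives a cycle $H$, and then $\chi(V\sm N[H])\le g(t-1)$. Therefore
\[
g(t)\le g(t-1)+C\bigl(g(\lceil t/2\rceil)+1\bigr).
\]
Summing gives $g(2t)\le3Ct\,g(t)$, and the bound follows.
\end{proof}

\section{Excluding large cliques}

We now cover a graph by few triangle-free sets. As in the work of Alon and Kleitman \cite{ak}, we first find a fractional cover and then round it with a net. Throughout this section $G$ is a nonempty graph, $\beta=\beta(G)$, $\omega=\omega(G)$, and
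\[
t=\lfloor\log\beta\rfloor+1,\qquad L=2^{\sqrt{t\log(\omega+1)}} .
\]
Since $\beta<2^t$, Fact~\ref{cycles} shows that $G$ does not have $t$ pairwise anticomplete trinity 0 cycles. Note that $L\ge2^{\sqrt t}\ge2$ and $t\le L^2$. All implied constants are absolute.

Given a probability measure $\nu$ on $V$, we say that $A\subseteq V$ is \emph{$\eps$-sparse} if $\nu(N(v)\cap A)\le\eps\nu(A)$ for every $v\in A$.

\begin{lemma}\label{sparse}
There is an absolute constant $C_0$ such that, for every $\nu$ and every $0<\eps\le1/2$, some $\eps$-sparse set has measure at least $(\eps/L)^{C_0}$.
\end{lemma}

\begin{proof}
Let $\lambda=(L/\eps)^{C_0}$ with $C_0\ge8$, and assume that every $\eps$-sparse set has measure less than $1/\lambda$. We estimate $Z(\lambda)$ in two ways.

Let $j=\lceil\sqrt{t/\log(\omega+1)}\,\rceil$ and $R=(\omega+1)^{j-1}$, so that $R\le L$ and $L^j\ge2^t$. The Ramsey number for a clique of size $\omega+1$ and a stable set of size $j$ is at most $\binom{\omega+j-1}{j-1}\le R$. Thus every sequence of $R$ vertices has $j$ terms which span no edge, and so $\sigma_j\binom Rj\ge1$. Consequently
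\[
Z(L^4)\ge(L^4/R)^j\ge2^{3t}\ge2\beta^2 .
\]
By Lemma~\ref{growth}, multiplying the argument by four at least squares $Z/\beta^2$. Hence $Z(4^iL^4)\ge2^{2^i}$ for all $i\ge0$. As $Z$ is increasing,
\begin{equation}\label{lower}
\log Z(\lambda)\ge\frac{\sqrt\lambda}{2L^2}.
\end{equation}

For the upper bound we use the method of Kleitman and Winston \cite{kw}. Let $w_v=e^{\lambda\nu(v)}-1$. For $A\subseteq V$, let $w(A)=\sum_{v\in A}w_v$ and $Z_A=\sum_{I\subseteq A}\prod_{v\in I}w_v$. We claim that, for every integer $h\ge0$,
\[
\nu(A)<(1-\eps)^{-h}/\lambda\quad\text{implies}\quad Z_A\le3(1+w(A))^h .
\]
We use induction on $|A|$. If $\nu(A)<1/\lambda$, then $Z_A\le e^{\lambda\nu(A)}<3$. Otherwise $h\ge1$ and $A$ is not $\eps$-sparse, so some $v\in A$ has $\nu(A\sm N[v])\le(1-\eps)\nu(A)$. With $u=1+w(A)-w_v$, we get
\[
Z_A=Z_{A\sm\{v\}}+w_vZ_{A\sm N[v]}\le3u^h+3w_vu^{h-1}\le3(1+w(A))^h,
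\]
as claimed.

A single vertex is $\eps$-sparse, so $\nu(v)<1/\lambda$ and $w_v\le2\lambda\nu(v)$ for all $v$. Thus $w(V)\le2\lambda$. Taking $A=V$ and $h=\lceil\eps^{-1}\log\lambda\rceil$ gives $\log Z(\lambda)=O(\eps^{-1}\log^2\lambda)$. Since $L^2/\eps\le\lambda^{1/4}$, comparison with \eqref{lower} yields $\lambda^{1/4}=O(\log^2\lambda)$. But $\lambda\ge4^{C_0}$, so this is false when $C_0$ is large enough.
\end{proof}

\begin{corollary}\label{stable}
For every integer $a\ge1$, every set $U$ of at least $(2aL)^{C_0+1}$ vertices contains a stable set of size $a$.
\end{corollary}

\begin{proof}
Take $\nu$ uniform on $U$ and $\eps=1/(2a)$. We obtain $A\subseteq U$ with $|A|\ge2a$ which induces a graph of maximum degree at most $|A|/(2a)$. Now choose a stable set greedily in $A$.
\end{proof}

A family of sets \emph{shatters} $X$ if every subset of $X$ is the intersection of $X$ with a member of the family. The \emph{VC-dimension} of the family is the largest size of a shattered set. We use two facts about families of VC-dimension at most $D$, where $D\ge1$, on a finite ground set.

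\begin{itemize}
\item The members have at most $(|X|+1)^D$ distinct intersections with any set $X$ (Sauer \cite{sauer} and Shelah \cite{shelah}).
\item For every probability measure on the ground set and every $0<\eta\le1/2$, there is a set of size at most $(D/\eta)^{O(1)}$ meeting all members of measure at least $\eta$ (Haussler and Welzl \cite{hw}). Such a set is an \emph{$\eta$-net}.
\end{itemize}

\begin{lemma}\label{vc}
The family $\{N(v):v\in V\}$ has VC-dimension at most $L^{O(1)}$.
\end{lemma}

\begin{proof}
Since $t\le L^2$, there is a positive integer $a\le L^{O(1)}$ with $2^a\ge(4(a+1)^{3t}L)^{C_0+1}$. Suppose that some set of at least $(2aL)^{C_0+1}$ vertices is shattered. By Corollary~\ref{stable}, it contains a stable set $A$ of size $a$. Choose $2^a$ vertices with distinct neighborhoods in $A$. By Corollary~\ref{stable} again, they contain a stable set $B$ of size $2(a+1)^{3t}$. By the Sauer--Shelah bound, the neighborhoods of the vertices of $B$ shatter some $A'\subseteq A$ of size $3t$.

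Split $A'$ into $t$ triples. For each pair inside a triple, take a vertex of $B$ whose neighborhood in $A'$ is exactly this pair. These vertices and $A'$ form $t$ pairwise anticomplete induced $6$-cycles, a contradiction.
\end{proof}

\begin{theorem}\label{twoparam}
There is an absolute constant $C$ such that every nonempty graph satisfies
\[
\log\chi\le C\sqrt{\log(2\beta)\,\log(\omega+1)} .
\]
\end{theorem}

\begin{proof}
We have to show that $\chi(G)\le L^{O(1)}$. Let $D=L^{O(1)}$ be the bound of Lemma~\ref{vc}. Let $h=L^{O(1)}$ be a positive integer bounding the size of nets for this dimension and $\eta=1/(12t)$. Let $\mathcal T$ be the family of all triangle-free sets of the form $V\sm N(Q')$ with $|Q'|\le h+3t$.

We claim that every probability measure $\nu$ on $V$ gives measure at least $\theta=\frac12(4hL)^{-C_0}$ to some member of $\mathcal T$. By Lemma~\ref{sparse}, there is a $\frac1{4h}$-sparse set $A$ with $\nu(A)\ge2\theta$. Let $Q\subseteq A$ be a $\frac1{12t}$-net of size at most $h$ for the sets $N(v)\cap A$, $v\in V$, under $\nu$ conditioned on $A$. Then $\nu(N(Q)\cap A)\le\nu(A)/4$, and every vertex $v\notin N(Q)$ has $\nu(N(v)\cap A)<\nu(A)/(12t)$. Take a maximal family of pairwise anticomplete triangles in $V\sm N(Q)$. There are fewer than $t$ of them. Let $Q'$ consist of $Q$ and their vertices. Then $V\sm N(Q')$ is triangle-free and contains at least half of the measure of $A$. This proves the claim.

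By the minimax theorem, there is a probability measure on $\mathcal T$ under which each of the sets
\[
\mathcal T_v=\{T\in\mathcal T:v\in T\}\qquad(v\in V)
\]
has measure at least $\theta$. Suppose that these sets shatter $z$ members of $\mathcal T$. Which of these members contain $v$ depends only on the neighbors of $v$ in a fixed set of at most $z(h+3t)$ vertices. So $2^z\le(z(h+3t)+1)^D$, and $z\le L^{O(1)}$. Hence the sets $\mathcal T_v$ have a $\theta$-net of size at most $L^{O(1)}$. In other words, $V$ is covered by $L^{O(1)}$ triangle-free sets. By Theorem~\ref{trianglefree}, each of them has chromatic number at most $2^{O(\log^2(2t))}\le L^{O(1)}$.
\end{proof}

\begin{corollary}\label{bigclique}
There is an absolute constant $c>0$ such that every graph with $\chi\ge\beta$ satisfies $\omega+1\ge\chi^c$.
\end{corollary}

\begin{proof}
We may assume that $\chi\ge2$. Then $\log(2\beta)\le2\log\chi$, so we can take $c=1/(2C^2)$.
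\end{proof}

\section{Cascades}

We define \emph{cascades} of \emph{width} $R$ by induction on their \emph{depth}. Every set of vertices contains a cascade of depth $0$. A set $U$ contains a cascade of depth $i\ge1$ if there is a clique $Y\subseteq U$ with $|Y|\ge R$ such that, for every $y\in Y$, the set $U\sm N[y]$ contains a cascade of depth $i-1$.

Different branches of a cascade may share vertices, and the edges between them are arbitrary. The next theorem is the key to the proof: however the branches interact, a cascade of large constant depth makes $\beta$ exceed any given power of the width.

\begin{theorem}\label{cascade}
For every $\gamma>0$ there are $d$ and $k_0$ such that the following holds for all $k\ge k_0$. If $G$ contains a cascade of depth $d$ and width $k^\gamma$, then $\beta(G)>k$.
\end{theorem}

\begin{proof}
Let $q=\lceil10/\gamma\rceil+2$, $d=(q+1)^{q+1}$ and $s=\lfloor k^{\gamma/5}\rfloor$. We take $k_0$ so that $s$ is large compared with $q$ and $d$, and $s^{q-1}\ge k^2$. Assume for contradiction that $\beta(G)\le k$. Then
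\begin{equation}\label{small}
\beta(G)^2\le s^{q-1}\qquad\text{and}\qquad\omega(G)\le s^q .
\end{equation}
We will find an induced subgraph with at least $s^q/2$ maximal stable sets of bounded size.

We first measure how much of a cascade a set contains. Let $\Phi_0(U)=1$ and
\[
\Phi_i(U)=\max\Bigl\{1,\ \max_Y\ s^{-4}\sum_{y\in Y}\Phi_{i-1}(U\sm N[y])\Bigr\},
\]
where $Y$ ranges over the cliques of $U$. By induction, $\Phi_i(U)$ is nondecreasing in both $U$ and $i$. We write $\Phi=\Phi_d$. Our cascade has width at least $s^5$, so $\Phi(V)\ge s^d$.

\begin{fact}\label{random}
Every $U\subseteq V$ has a random stable subset $X(U)$, of size at most $d$, such that:
\begin{enumerate}
\item[(a)] for every $A\subseteq U$, we have $\mathbb P(X(U)\subseteq A)\le\Phi(A)/\Phi(U)$;
\item[(b)] if $p:U\to[0,1]$ has sum at most $s$ on every clique, then $\mathbb E\sum_{x\in X(U)}p(x)\le ds^{-3}$.
\end{enumerate}
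\end{fact}

\begin{proof}
We define $X_i(U)$ by induction, and set $X(U)=X_d(U)$. If $\Phi_i(U)=1$, let $X_i(U)=\emptyset$. Otherwise fix a clique $Y$ attaining the maximum, choose $y\in Y$ with probability
\[
\frac{\Phi_{i-1}(U\sm N[y])}{s^4\,\Phi_i(U)},
\]
and let $X_i(U)=\{y\}\cup X_{i-1}(U\sm N[y])$. Each of these probabilities is at most $s^{-4}$. So each of the at most $d$ choices contributes at most $s^{-3}$ to the expectation in (b).

We prove (a) for $X_i$ and $\Phi_i$ by induction. It is trivial if $\Phi_i(U)=1$. Otherwise
\[
\mathbb P(X_i(U)\subseteq A)\le\sum_{y\in Y\cap A}\frac{\Phi_{i-1}(U\sm N[y])}{s^4\,\Phi_i(U)}\cdot\frac{\Phi_{i-1}(A\sm N[y])}{\Phi_{i-1}(U\sm N[y])}\le\frac{\Phi_i(A)}{\Phi_i(U)} .\qedhere
\]
\end{proof}

An \emph{$\eps$-system} in $U$ is a family of pairs $(I_a,A_a)$, where $I_a\subseteq U$ is stable and $A_a\subseteq U\sm N[I_a]$, such that for all distinct indices $a,b$:
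\begin{itemize}
\item $I_a\cup I_b$ is not stable;
\item every $x\in(I_b\cup A_b)\sm N[I_a]$ satisfies $\Phi(A_a\sm N[x])\le\eps\,\Phi(A_a)$.
\end{itemize}
By Fact~\ref{random}(a), the stable set $I_a\cup X(A_a)$ then dominates any given vertex of another pair with probability at least $1-\eps$. The next fact produces a system with $s$ pairs.

\begin{fact}\label{split}
If $\Phi(U)>1$ and $0<\delta\le s^{-q}$, then there is a $2\delta$-system of $s$ pairs in $U$, with $|I_a|\le q$ and $\Phi(A_a)\ge\delta^q\Phi(U)$ for all $a$.
\end{fact}

\begin{proof}
Say that $j$ is \emph{feasible} if some union $W$ of $j$ cliques of $U$ contains at least $s^j$ stable sets $I$ with
\[
|I|=j\qquad\text{and}\qquad\Phi(U\sm N[I])\ge\delta^j\Phi(U).
\]
These sets $I$ are maximal stable sets of $W$. By Lemma~\ref{maximal} and \eqref{small}, $q$ is not feasible, as $s>4^q$.

On the other hand, $1$ is feasible. Indeed, let $Y$ be a clique attaining $\Phi(U)$, so that $\sum_{y\in Y}\Phi(U\sm N[y])\ge s^4\Phi(U)$. Each term is at most $\Phi(U)$. The terms smaller than $\delta\Phi(U)$ have sum at most $\Phi(U)$, because $|Y|\le s^q$. So there are at least $s^4-1\ge s$ other terms.

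Thus we can choose $1\le j<q$ such that $j$ is feasible and $j+1$ is not. Let $W$ be the corresponding union of cliques, and let $\mathcal F$ be the family of stable sets, so $|\mathcal F|\ge s^j\ge s$. Say that $x\in U$ \emph{extends} $I\in\mathcal F$ if
\[
x\notin N[I]\qquad\text{and}\qquad\Phi(U\sm N[I\cup\{x\}])\ge\delta^{j+1}\Phi(U).
\]
Let $p(x)$ be the proportion of the members of $\mathcal F$ which $x$ extends. If $x$ extends $I$, then $x\notin W$, so the set $I\cup\{x\}$ determines both $I$ and $x$. For every clique $Y\subseteq U$, the set $W\cup Y$ fails to make $j+1$ feasible. Hence $|\mathcal F|\sum_{x\in Y}p(x)<s^{j+1}$, and $p$ has sum at most $s$ on every clique.

Choose distinct $I_1,\dots,I_s\in\mathcal F$ uniformly at random. Let $U_a=U\sm N[I_a]$, and let $A_a$ be the set of vertices of $U_a$ which extend no $I_b$ with $b\ne a$. Given $I_a$, a vertex $x\in U_a$ lies outside $A_a$ with probability at most
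\[
(s-1)\,\frac{p(x)|\mathcal F|}{|\mathcal F|-1}\le s\,p(x).
\]
For fixed $I_1,\dots,I_s$, let $\pi_a$ be the probability that $X(U_a)\not\subseteq A_a$. By Fact~\ref{random}(b), the mean of $\pi_a$ is at most $ds^{-2}$. So we can fix $I_1,\dots,I_s$ with $\sum_a\pi_a\le d/s\le1/2$. Fact~\ref{random}(a) now gives, for every $a$,
\[
\Phi(A_a)\ge\tfrac12\Phi(U_a)\ge\tfrac12\delta^j\Phi(U)\ge\delta^q\Phi(U).
\]

Let $a\ne b$. Since $I_a$ and $I_b$ are distinct maximal stable sets of $W$, their union is not stable, and $I_b\subseteq N[I_a]$. A vertex $x\in A_b\sm N[I_a]$ does not extend $I_a$, so
\[
\Phi(A_a\sm N[x])\le\Phi(U\sm N[I_a\cup\{x\}])<\delta^{j+1}\Phi(U)\le2\delta\,\Phi(A_a).\qedhere
\]
\end{proof}

We now iterate this. Take an $\eps$-system $(I_a,A_a)$ in $V$ with all $\Phi(A_a)>1$. Apply Fact~\ref{split} in each $A_a$, with the same $\delta$, to get pairs $(I_{a,i},A_{a,i})$ for $1\le i\le s$. We claim that the pairs $(I_a\cup I_{a,i},A_{a,i})$ form a $\max(2\delta,\eps\delta^{-q})$-system. For two pairs with the same $a$, both conditions come from Fact~\ref{split}. For two pairs with indices $a\ne b$, the set $I_a\cup I_b$ is already not stable. Moreover, every vertex $x$ of the second pair lies in $I_b\cup A_b$, so if $x\notin N[I_a]$ then
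\[
\Phi(A_{a,i}\sm N[x])\le\eps\,\Phi(A_a)\le\eps\delta^{-q}\,\Phi(A_{a,i}).
\]

Start with the single pair $(\emptyset,V)$ and perform $q$ such refinements, using
\[
\delta_r=s^{-(q+1)^{q+1-r}}
\]
in round $r$. Since $\delta_{r-1}=\delta_r^{q+1}$, we have a $2\delta_r$-system after round $r$. The process never stops early, because all the sets $A_a$ which occur satisfy
\[
\Phi(A_a)\ge s^d\prod_{r=1}^q\delta_r^{\,q}=s^{q+1}>1 .
\]
We end with a $2s^{-q-1}$-system of $s^q$ pairs $(I_a,A_a)$, in which $|I_a|\le q^2$.

Choose the sets $X(A_a)$ independently, and let $J_a=I_a\cup X(A_a)$. These are stable sets of size at most $\ell=q^2+d$. They are distinct, since the union of any two is not stable. Let $J$ be the union of all of them. Fix $a$, and condition on the sets $J_b$ with $b\ne a$. If $J_a$ is not a maximal stable set of $J$, then one of their at most $\ell s^q$ vertices $x$ satisfies $x\notin N[I_a]$ and $X(A_a)\subseteq A_a\sm N[x]$. By Fact~\ref{random}(a), this has probability at most
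\[
\ell s^q\cdot2s^{-q-1}\le1/2 .
\]
So for some outcome, $J$ has at least $s^q/2$ maximal stable sets of size at most $\ell$. By Lemma~\ref{maximal} and \eqref{small}, it has at most $4^\ell s^{q-1}$. This is a contradiction, since $s$ is large.
\end{proof}

\section{The Betti sum is almost linear in the chromatic number}

It remains to find a cascade in a graph where $\chi$ is much larger than $\beta$. For a nonempty set $U$, let
\[
\rho(U)=\max_{A\subseteq U}\frac{\chi(A)}{\beta(A)},
\]
and let $\rho(\emptyset)=1$. Then $\rho\ge1$. We first show that a large ratio passes to the non-neighbors of some vertex. Sorting the vertices by their non-neighbors in a maximal clique is a familiar step, used by Wagon \cite{wagon} and by Dvo\v{r}\'ak and Pek\'arek \cite{dp}. Lemma~\ref{clique} allows us to do it at only a logarithmic cost.

\begin{lemma}\label{descend}
Let $k,r\ge1$. If $\chi(U)\le k$ and $\rho(U\sm N[y])\le r$ for every $y\in U$, then $\chi(U)\le2r\log(2k)\,\beta(U)$.
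\end{lemma}

\begin{proof}
Let $Y$ be a maximal clique of $U$. For $T\subseteq Y$, let $U_T=\bigcup_{y\in T}(U\sm N(y))$. Then $U_\emptyset=\emptyset$, and $U_Y=U$ by maximality.

Let $T\subseteq Y$ be nonempty, and define the sets $P_y$ as in Lemma~\ref{clique}. Some $y\in T$ has $\beta(P_y)\le2\beta(U)/|T|$. We have $U_T\sm U_{T\sm\{y\}}=\{y\}\cup P_y$. Since $P_y\subseteq U\sm N[y]$, this set has chromatic number $\max(1,\chi(P_y))\le r\beta(P_y)$. Therefore
\[
\chi(U_T)\le\chi(U_{T\sm\{y\}})+\frac{2r\beta(U)}{|T|}.
\]
We start from $T=Y$ and remove one vertex at a time. As $|Y|\le k$, the sum of the numbers $1/|T|$ is at most $\log(2k)$.
\end{proof}

\begin{theorem}\label{final}
There is an absolute constant $C$ such that every graph with chromatic number $k\ge4$ has an induced subgraph $H$ with
\[
bn(H)\ \ge\ |f(H)|\ \ge\ \frac{k}{(\log k)^{C\log\log k}} .
\]
\end{theorem}

\begin{proof}
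For real $k\ge1$, let $\rho_k$ be the supremum of $\rho(G)$ over all graphs with $\chi(G)\le k$, so that $1\le\rho_k\le k$. Take $c$ from Corollary~\ref{bigclique}, and take $d$ from Theorem~\ref{cascade} with $\gamma=c/3$. We show that, for all large enough $k$,
\begin{equation}\label{recursion}
\rho_k\le(4\log(2k))^d\,\rho_{\sqrt k}.
\end{equation}
After $O(\log\log k)$ applications of \eqref{recursion} the index is bounded. Hence $\rho_k\le(\log k)^{O(\log\log k)}$, which is the theorem.

Let $K=4\log(2k)$ and $r=\rho_{\sqrt k}$. If \eqref{recursion} fails, there is a graph $G$ with $K^dr\beta(G)<\chi(G)\le k$. In particular $\beta(G)\le k$. We prove by induction on $i$ that every $U\subseteq V$ with $\rho(U)>K^ir$ contains a cascade of depth $i$ and width $k^{c/3}$.

This is trivial for $i=0$, so let $i\ge1$. Passing to a subset, we may assume that $\chi(U)>K^ir\beta(U)$. By the definition of $r$, this forces $\chi(U)>\sqrt k$. Let
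\[
B=\{y\in U:\rho(U\sm N[y])\le K^{i-1}r\}.
\]
Lemma~\ref{descend}, applied to $B$, gives $\chi(B)\le\frac12K^ir\beta(U)<\frac12\chi(U)$. Hence
\[
\chi(U\sm B)>\tfrac12\chi(U)\ge\beta(U)\ge\beta(U\sm B).
\]
By Corollary~\ref{bigclique}, $U\sm B$ contains a clique $Y$ of size at least $(\sqrt k/2)^c-1\ge k^{c/3}$. For every $y\in Y$ we have $\rho(U\sm N[y])>K^{i-1}r$, so $U\sm N[y]$ contains a cascade of depth $i-1$. This completes the induction.

Thus $G$ contains a cascade of depth $d$ and width $k^{c/3}$. Theorem~\ref{cascade} gives $\beta(G)>k$, a contradiction.
\end{proof}

\end{document}
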